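\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[On the Morawetz estimate]{On the Morawetz estimate \\ in dimension and codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical Morawetz estimate for the defocusing equation
$$\Box u+m^2u+|u|^{p-1}u=0$$
has been available only in dimension $n\geq 3$. We prove that it holds in the plane, and that in higher dimension the distance to a point can be replaced by the distance to a subspace of codimension two. More precisely, if $x=(y,z)\in\R^2\times\R^{n-2}$ and $1<p\leq 5$, then
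$$\int_\R\int_{\R^n}\frac{|u|^{p+1}}{|y|}\,dxdt+\sup_{R>0}\frac 1R\int_\R\int_{|y|<R}|\nabla_y u|^2\,dxdt\leq CE,$$
where $E$ is the energy and $C$ depends only on $p$. This includes the critical $NLW$, and the analogous estimate holds for $NLS$. No smallness, symmetry or scattering is assumed. The proof rests on a nonlocal skew--symmetric multiplier. For $m=0$ a second argument gives the Morawetz estimate in dimensions one and two for every $p>1$.
\end{abstract}

\maketitle

This paper concerns the global solutions, real or complex valued, of the defocusing wave and Klein--Gordon equations
\begin{equation}\label{wave}
\Box u+m^2u+|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R^n,
\end{equation}
where $\Box=\partial_t^2-\Delta$, $m\geq 0$ and $p>1$. We say that a solution belongs to the class $X$ if
\begin{equation}\label{X}
\nabla_{t,x}u,\ mu\in\mathcal C(\R;L^2(\R^n)),\qquad
u\in\mathcal C(\R;L^{p+1}(\R^n))\cap L^p_{loc}(\R;L^{2p}(\R^n)),
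\end{equation}
and if its energy
$$E=\int_{\R^n}e(t,x)\,dx,\qquad e=\frac12|\nabla_{t,x}u|^2+\frac{m^2}2|u|^2+\frac{|u|^{p+1}}{p+1},$$
is independent of $t$. For $n\leq2$ the last condition in \eqref{X} follows from the others. For $3\leq n\leq 6$ and $p\leq\frac{n+2}{n-2}$ it is a Strichartz bound, enjoyed by the global solution issuing from any data of finite energy (see \cite{gv}, \cite{kap}, \cite{shst}).

The basic dispersive information on large solutions is the estimate of Morawetz \cite{mor}:
\begin{equation}\label{classical}
\int_\R\int_{\R^n}\frac{|u|^{p+1}}{|x|}\,dxdt\leq CE,\qquad n\geq3.
\end{equation}
Its analogue for $NLS$ is due to Lin and Strauss \cite{ls}. Both come from the multiplier $\nabla\psi\cdot\nabla u+\frac12\Delta\psi\,u$, which produces the density
\begin{equation}\label{density}
\nabla\bar u\,D^2\psi\,\nabla u-\frac14|u|^2\Delta^2\psi+\kappa|u|^{p+1}\Delta\psi,
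\qquad \kappa\equiv\frac12-\frac1{p+1}.
\end{equation}
For the critical $NLW$ in dimension $n\geq3$, Vega and Visciglia \cite{vv} computed the space--time integral of \eqref{density} exactly. They deduced the behaviour for large $R$ of the localized energy $\frac1R\int\int_{|x|<R}|\nabla u|^2$, a quantity of Morrey--Campanato type (see \cite{pev}).

The restriction $n\geq 3$ comes from the second term in \eqref{density}. In the plane $\Delta^2|x|=|x|^{-3}$ has the wrong sign, and changing $\psi$ does not help. Indeed if $n\leq2$, then a convex Lipschitz function with $\Delta^2\psi\leq0$ is affine, since positive superharmonic functions are constant.

The large data theory in low dimension has therefore been built on substitutes for \eqref{classical}. Nakanishi \cite{nak1}, \cite{nak2} found estimates whose weights decay in time, like $(|t|+|x|)^{-1}$; see also \cite{lsw} for the planar wave equation. For $NLS$ one has the bilinear estimates of \cite{cgt} and \cite{plv}. On the line there are virial estimates for odd solutions \cite{kmm} and averaged decay estimates \cite{lt}. For linear equations local energy bounds follow from Fourier analysis (see for instance \cite{kpv}), but the bad sign is felt even there when one works in physical space \cite{gau}. As far as we know, it has remained undecided whether \eqref{classical} itself is true for $n\leq2$.

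Our aim is to show that the obstruction lies in the multiplier and not in the estimate. For $n\geq2$ we write
$$x=(y,z)\in\R^2\times\R^{n-2},$$
and we denote by $\nabla_\tau$ the angular part of the gradient $\nabla_y$. The main result is the following.

\begin{thm}\label{main}
Let $n\geq2$, $1<p\leq5$, $m\geq0$, and let $u\in X$ be a solution to \eqref{wave}. Then
\begin{equation}\label{mainest}
\int_\R\int_{\R^n}\frac{|u|^{p+1}+|\nabla_\tau u|^2}{|y|}\,dxdt
+\sup_{R>0}\frac1R\int_\R\int_{|y|<R}|\nabla_yu|^2\,dxdt\leq CE,
\end{equation}
where $C$ depends only on $p$.
\end{thm}

\begin{remark}
For $n=2$ this is the Morawetz estimate in the plane. For $n\geq3$ it is stronger than \eqref{classical}, because $|y|\leq|x|$, and the range of $p$ contains all the subcritical and critical powers. For example, the solutions of the critical $NLW$ in $\R^3$ satisfy
$$\int_\R\int_{\R^3}\frac{|u|^6}{\operatorname{dist}(x,\ell)}\,dxdt\leq CE\qquad\hbox{for every line }\ell\subset\R^3.$$
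\end{remark}

\begin{remark}
By dominated convergence, \eqref{mainest} gives
$$\lim_{R\to\infty}\frac1R\int_\R\int_{|y|<R}(|u|^{p+1}+|\nabla_\tau u|^2)\,dxdt=0.$$
The corresponding statement on balls is proved in \cite{vv} for the critical $NLW$ in dimension $n\geq 3$.
\end{remark}

The multiplier behind theorem \ref{main} acts only on $y$, so it applies equally to
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^{p-1}u,\qquad(t,x)\in\R\times\R^n.
\end{equation}

\begin{thm}\label{schr}
Let $n\geq2$, $1<p\leq5$, and let $u\in\mathcal C(\R;H^1(\R^n))\cap L^p_{loc}(\R;L^{2p}(\R^n))$ be a solution to \eqref{nls}. Then the l.h.s. of \eqref{mainest} is bounded by
$$C\sup_{t\in\R}\|(-\Delta_y)^{\frac14}u(t)\|^2_{L^2(\R^n)},$$
where $C$ depends only on $p$.
\end{thm}

For the massless equation we can treat all powers, and also the line. Together with \eqref{classical}, the next result provides a Morawetz estimate for $NLW$ in every dimension and for every $p>1$.

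\begin{thm}\label{low}
Let $m=0$, $p>1$, and let $u\in X$ be a solution to \eqref{wave}. If $n=2$, then \eqref{mainest} holds. If $n=1$, then
\begin{equation}\label{line}
\int_\R e(t,x)\,dt\leq CE\qquad\hbox{for a.e. }x\in\R.
\end{equation}
In both cases $C$ depends only on $p$.
\end{thm}

\begin{remark}
We do not know whether theorems \ref{main} and \ref{schr} hold for $p>5$, apart from the case in theorem \ref{low}. We also leave open the one--dimensional estimate for $m>0$ and for $NLS$.
\end{remark}

As a by--product of theorem \ref{main} we extend to axial symmetry a bound that Ginibre, Soffer and Velo \cite{gsv} obtained for radial solutions of the critical $NLW$ (in this form it is recorded in \cite{tao}). It should be compared with the exponential bound proved in \cite{tao} for general data, and with the results of \cite{bd} under another partial symmetry.

\begin{cor}\label{axial}
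Let $n=3$, $p=5$, and let $u\in X$ be a solution to \eqref{wave} that is invariant under the rotations about a line. Then
$$\int_\R\int_{\R^3}|u|^8\,dxdt\leq CE^2.$$
\end{cor}

Let us describe the idea of the proof. The Morawetz multiplier in the plane is $D=\partial_r+\frac1{2r}$. Constants have no Dirichlet energy, so a positive commutator with $-\Delta$ calls for a multiplier that annihilates them, whereas $D1=\frac1{2r}$. We subtract from $D$ a skew--symmetric average $K$ of dilations such that $K1=\frac1{2r}$. The operator $D-K$ is not differential, so its pairing with the nonlinearity is no longer given by an integration by parts. The point is that one and the same $K$ makes both the linear and the nonlinear term positive.

Functions of the generator of dilations have been used as propagation observables by Soffer \cite{sof}. Our treatment of the nonlinear term is in the spirit of the two--point inequalities used for semigroups on $L^q$ (see \cite{lp}). The proof of theorem \ref{low} uses a local multiplier whose scale depends on time, as in \cite{dod}. The scale is selected by the local energy, in the manner of the auxiliary function of \cite{shen}.

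\vspace{0.1cm}

{\bf Notation.}

\vspace{0.1cm}

\noindent We write $F(v)=|v|^{p-1}v$ and $(v,w)=\re\int v\bar w$. The letters $c,C$ denote positive constants that depend at most on $p$.

\noindent On $\R^2$ we use polar coordinates $(r,\theta)$. We denote by $v^\circ(r)$ the mean of $v$ on the circle of radius $r$, and we put $v^\perp=v-v^\circ$. On every circle
\begin{equation}\label{wirt}
\int|v^\perp|^2\,d\theta\leq r^2\int|\nabla_\tau v|^2\,d\theta.
\end{equation}

\noindent We shall use the functionals
$$P(v)=\int_{\R^2}\frac{|v|^{p+1}}r\,dy,\qquad
Q_R(v)=\int_{\R^2}\frac{|\nabla_\tau v|^2}r\,dy+\frac1R\int_{R<r<2R}|\partial_rv|^2\,dy.$$

\noindent We denote by $Y$ the space of $v\in L^{p+1}(\R^2)$ with $\nabla v\in L^2(\R^2)$. By the Gagliardo--Nirenberg inequality $Y\subset L^q$ for $p+1\leq q<\infty$. Hence $P$ and $F:Y\to L^2$ are continuous. By truncation and mollification $C_0^\infty(\R^2)$ is dense in $Y$.

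\section{On nonlocal multipliers in the plane}

We call \emph{multiplier} a linear operator $M:C_0^\infty(\R^2)\to L^2(\R^2)$ such that
\begin{equation}\label{mult}
\int Mv\,\bar w\,dy=-\int v\,\overline{Mw}\,dy,\qquad\|Mv\|_{L^2}\leq\|M\|\,\|\nabla v\|_{L^2}
\end{equation}
for some finite constant $\|M\|$. We can write $M=\tilde M\nabla$ with $\tilde M$ bounded on $L^2$, and this defines $Mv$ whenever $\nabla v\in L^2$. By density $(v,Mv)=0$ for all $v\in H^1(\R^2)$.

Consider an odd kernel given by a finite sum
\begin{equation}\label{kernel}
\mu(s)=\sgn(s)\sum_{b\geq1}c_b\,e^{-b|s|},\qquad
\int_\R e^{s/2}\mu(s)\,ds=\sum_b\frac{c_b}{b^2-\frac14}=1,
\end{equation}
with real coefficients and $c_1\geq0$. We associate with it the operator
$$M_\mu=D-K_\mu,\qquad Dv=\partial_rv+\frac v{2r},\qquad
K_\mu v=\frac1{2r}\int_\R e^{s/2}\,v^\circ(e^sr)\,\mu(s)\,ds.$$
By the normalization in \eqref{kernel}, $M_\mu$ annihilates the constants.

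\begin{lem}\label{ismult}
The operator $M_\mu$ is a multiplier.
\end{lem}

\noindent{\bf Proof.}
The operator $D$ is skew--symmetric because $r(Dv\,\bar w+v\,\overline{Dw})=\partial_r(rv\bar w)$. Next,
$$\int K_\mu v\,\bar w\,dy=\pi\int_\R\int_0^\infty e^{s/2}v^\circ(e^sr)\,\overline{w^\circ(r)}\,\mu(s)\,drds.$$
The substitution $r\to e^{-s}r$, followed by $s\to-s$, exchanges $v^\circ$ and $\overline{w^\circ}$ and changes the sign, since $\mu$ is odd. Thus $K_\mu$ is skew--symmetric. Finally, by \eqref{kernel},
$$M_\mu v=\partial_rv+\frac{v^\perp}{2r}+\frac12\int_\R e^{s/2}\,\frac{v^\circ(r)-v^\circ(e^sr)}r\,\mu(s)\,ds.$$
In the variable $\log r$ a dilation is a translation, so
$$\Big\|\frac{v^\circ(r)-v^\circ(e^sr)}r\Big\|_{L^2(\R^2)}\leq|s|\,\|\partial_rv^\circ\|_{L^2(\R^2)}.$$
The bound in \eqref{mult} follows from this, \eqref{wirt} and the Minkowski inequality.

\hfill$\Box$

Next we compute the commutator with the Laplacian. For $q>0$ put
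\begin{equation}\label{W}
W_\mu(q)=-\frac12+\sum_bc_b\left(4+\frac{(b-\frac32)^2(b-1)}{(b-1)^2+q}-\frac{(b+\frac32)^2(b+1)}{(b+1)^2+q}\right).
\end{equation}

\begin{lem}\label{linear}
For every $v\in C_0^\infty(\R^2)$ we have
$$(-\Delta v,M_\mu v)\geq\frac34\int\frac{|\nabla_\tau v|^2}r\,dy
+\frac12\Big(\inf_{q>0}W_\mu(q)\Big)\int\frac{|v^\circ-v(0)|^2}{r^3}\,dy.$$
\end{lem}

\noindent{\bf Proof.}
Put $w=v^\circ-v(0)$. Both $\Delta$ and $M_\mu$ annihilate the constants and respect the splitting $v=v^\circ+v^\perp$. Hence
\begin{equation}\label{split}
(-\Delta v,M_\mu v)=(-\Delta v^\perp,Dv^\perp)+(-\Delta w,Dw)+(\Delta w,K_\mu w).
\end{equation}

\vspace{0.1cm}

{\em First step: the local terms}

\vspace{0.1cm}

\noindent Let $\varphi$ be either $v^\perp$ or $w$. It is smooth, vanishes at the origin and is constant for large $r$. With $g=r^{1/2}\varphi$ we have $D\varphi=r^{-1/2}\partial_rg$ and
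$$\Delta\varphi=r^{-1/2}\Big(\partial_r^2g+\frac{g}{4r^2}+\frac{\partial_\theta^2g}{r^2}\Big).$$
The quantities $|\partial_rg|^2$, $r^{-2}|g|^2$ and $r^{-2}|\partial_\theta g|^2$ vanish as $r\to0$ and as $r\to\infty$. An integration by parts therefore gives
$$(-\Delta\varphi,D\varphi)=\int\Big(\frac{|\nabla_\tau\varphi|^2}r-\frac{|\varphi|^2}{4r^3}\Big)dy.$$
By \eqref{wirt}, the first term in \eqref{split} is at least $\frac34\int r^{-1}|\nabla_\tau v|^2dy$. The second one equals $-\frac14\int r^{-3}|w|^2dy$.

\vspace{0.1cm}

{\em Second step: the nonlocal term}

\vspace{0.1cm}

\noindent Write $r=e^\rho$ and $w=e^{\rho/2}h(\rho)$, so that $h$ is a Schwartz function. Then
$$\Delta w=e^{-3\rho/2}\big(\partial_\rho+\tfrac12\big)^2h,\qquad
K_\mu w=\tfrac12e^{-\rho/2}\int_\R h(\rho+s)\,e^s\mu(s)\,ds.$$
With $\hat h(\xi)=\int e^{-i\xi\rho}h\,d\rho$ we introduce the even function
$$A(s)=\re\int h(\rho)\overline{h(\rho+s)}\,d\rho=\frac1{2\pi}\int|\hat h(\xi)|^2\cos(s\xi)\,d\xi.$$
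Since $e^s\mu(s)$ is bounded, we obtain
\begin{equation}\label{nonloc}
(\Delta w,K_\mu w)=\pi\int_\R\big(A''-A'+\tfrac14A\big)\,e^s\mu(s)\,ds.
\end{equation}
Moreover $\int r^{-3}|w|^2dy=2\pi A(0)=\int|\hat h|^2d\xi$.

Let $\mathcal L(\alpha)=\int_0^\infty A(s)e^{-\alpha s}ds$. Then $\mathcal L(0)=\frac12|\hat h(0)|^2\geq0$, and
$$\mathcal L(\alpha)=\frac1{2\pi}\int\frac\alpha{\alpha^2+\xi^2}\,|\hat h(\xi)|^2\,d\xi\qquad\hbox{for }\alpha>0.$$
Since $A'(0)=0$, for $\alpha\geq0$ we have
$$\int_0^\infty\big(A''\mp A'+\tfrac14A\big)e^{-\alpha s}ds=(\pm1-\alpha)A(0)+\big(\alpha\mp\tfrac12\big)^2\mathcal L(\alpha).$$
We use the upper sign with $\alpha=b-1$ on the half--line $s>0$. On $s<0$, after the change $s\to-s$, we use the lower sign with $\alpha=b+1$. Then \eqref{nonloc} becomes
$$(\Delta w,K_\mu w)=\pi\sum_bc_b\Big(4A(0)+\big(b-\tfrac32\big)^2\mathcal L(b-1)-\big(b+\tfrac32\big)^2\mathcal L(b+1)\Big).$$
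Consequently the last two terms in \eqref{split} add up to
$$\frac12\int W_\mu(\xi^2)|\hat h(\xi)|^2d\xi+\frac\pi8\,c_1|\hat h(0)|^2.$$
Since $c_1\geq0$, the proof is complete.

\hfill$\Box$

To estimate the nonlinear term we introduce
\begin{equation}\label{B}
\omega=\frac{1+\sqrt5}2,\qquad s_0=6\log\omega,\qquad
B(s)=\begin{cases}\frac12\cosh\frac s2&\hbox{if }0\leq s\leq s_0,\\[2pt] \sinh\frac s3&\hbox{if }s\geq s_0.\end{cases}
\end{equation}

\begin{lem}\label{nonlinear}
Let $v\in C_0^\infty(\R^2)$. For every $p>1$ we have $|(F(v),M_\mu v)|\leq C(\mu)P(v)$. If $1<p\leq5$, then
\begin{equation}\label{accr}
(F(v),M_\mu v)\geq\kappa\Big(1-3\int_0^\infty B(s)|\mu(s)|\,ds\Big)P(v).
\end{equation}
\end{lem}

\noindent{\bf Proof.}
An integration by parts gives $(F(v),Dv)=\kappa P(v)$. By the H\"older inequality
$$|(F(v),K_\mu v)|\leq\frac12P(v)\int_\R e^{\kappa s}|\mu(s)|\,ds,$$
and the integral converges because $\kappa<\frac12$. This proves the first assertion.

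For the second one we keep the cancellation between $s$ and $-s$. Equip $(0,\infty)\times(0,2\pi)^2$ with the measure $d\nu=(2\pi)^{-1}dr\,d\theta\,d\theta'$, and for $s>0$ put
$$v_1=v(r,\theta),\qquad v_2=v(e^sr,\theta').$$
Then $\int|v_1|^{p+1}d\nu=P(v)$ and $\int|v_2|^{p+1}d\nu=e^{-s}P(v)$. In the contribution of $-s$ to $(F(v),K_\mu v)$ we substitute $r\to e^sr$ and exchange $\theta$ with $\theta'$. This gives
$$(F(v),K_\mu v)=\frac12\int_0^\infty e^{s/2}\mu(s)\int\re\big(F(v_1)\bar v_2-F(v_2)\bar v_1\big)\,d\nu\,ds.$$
By proposition \ref{twopoint} in Appendix I, the inner integral is at most $6\kappa e^{-s/2}B(s)P(v)$ in absolute value. Hence \eqref{accr} follows.

\hfill$\Box$

We need one more family of multipliers in order to recover the radial derivative.

\begin{lem}\label{radial}
For every $R>0$ there is a multiplier $L_R$, with $\|L_R\|\leq C$, such that for $v\in C_0^\infty(\R^2)$ and every $p>1$ we have $|(F(v),L_Rv)|\leq CP(v)$ and
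$$(-\Delta v,L_Rv)\geq\frac cR\int_{R<r<2R}|\partial_rv|^2\,dy-C\int\frac{|v-v(0)|^2}{r^3}\,dy.$$
\end{lem}

\noindent{\bf Proof.}
Fix a smooth nondecreasing function $a$ with $a=0$ on $[0,\frac12]$, $a=1$ on $[4,\infty)$ and $a'>0$ on $[1,2]$. For $j\geq0$ let $R_j=2^jR$ and
$$\Omega_j=\{R_j/2\leq r\leq8R_j\},\qquad\zeta_j=a(r/R_j)-a(r/R_{j+1}),\qquad\phi_j=\tfrac12(\zeta_j'+\zeta_j/r).$$
Then $\zeta_j$ is supported in $\Omega_j$, $\sum_j\zeta_j=a(r/R)$ and $\int\phi_j\,dy=0$. Let $\chi_j=R_j^{-2}\chi(y/R_j)$, where $\chi$ is a fixed smooth real function of integral one supported in $\{1<r<2\}$. We define
$$L_R=\sum_{j\geq0}L^j,\qquad
L^jv=\zeta_j\partial_rv+\phi_jv-\phi_j\int\chi_jv\,dy+\chi_j\int\phi_jv\,dy.$$
Each $L^j$ is skew--symmetric and annihilates the constants. Moreover $L^jv$ is supported in $\Omega_j$ and depends only on $v|_{\Omega_j}$. By the Poincar\'e inequality $\|L^jv\|_{L^2}\leq C\|\nabla v\|_{L^2(\Omega_j)}$. The annuli $\Omega_j$ have bounded overlap, so $\|L_R\|\leq C$.

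We have $(F(v),\zeta_j\partial_rv+\phi_jv)=2\kappa\int\phi_j|v|^{p+1}dy$. Using the H\"older inequality for the other two terms, we get
$$|(F(v),L^jv)|\leq CR_j^{-1}\int_{\Omega_j}|v|^{p+1}dy,$$
and the sum over $j$ is at most $CP(v)$.

Finally let $w=v-v(0)$, so that $(-\Delta v,L^jv)=(-\Delta w,L^jw)$. The differential part of $L^j$ contributes
$$\int\Big(\zeta_j'|\partial_rv|^2+\frac{\zeta_j}r|\nabla_\tau v|^2-\frac12\Delta\phi_j\,|w|^2\Big)dy.$$
In the two terms of rank one we move $\Delta$ onto $\phi_j$ and $\chi_j$. These terms, and the one containing $\Delta\phi_j|w|^2$, are bounded by $CR_j^{-3}\int_{\Omega_j}|w|^2dy$. We conclude by summing over $j$.

\hfill$\Box$

\section{On the choice of the kernel}

Lemmas \ref{linear} and \ref{nonlinear} impose competing conditions on $\mu$. Both are met by
\begin{equation}\label{mu0}
\mu_0(s)=\sgn(s)\Big(\frac{267}{200}\,e^{-|s|}-\frac{49}{25}\,e^{-\frac32|s|}+\frac34\,e^{-2|s|}\Big).
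\end{equation}
Indeed we check in Appendix II that $\mu_0$ satisfies \eqref{kernel} and
\begin{equation}\label{numbers}
W_{\mu_0}(q)>0\ \hbox{ for all }q>0,\qquad\int_0^\infty B(s)|\mu_0(s)|\,ds<0.332.
\end{equation}
The next proposition collects all that we shall use about multipliers.

\begin{prop}\label{stat}
There exist multipliers $M$ and $M_R$, $R>0$, with norms bounded by an absolute constant, that have the following properties. If $v\in Y$ and $\nabla v\in H^1(\R^2)$, then
\begin{equation}\label{statlin}
(-\Delta v,Mv)\geq0,\qquad(-\Delta v,M_Rv)\geq c\,Q_R(v).
\end{equation}
If $v\in Y$, then
\begin{equation}\label{statM}
(F(v),Mv)\geq\frac\kappa{250}\,P(v)\qquad\hbox{for }1<p\leq5,
\end{equation}
\begin{equation}\label{statMR}
|(F(v),M_Rv)|\leq CP(v)\qquad\hbox{for every }p>1.
\end{equation}
\end{prop}

\noindent{\bf Proof.}
By truncation and mollification it is enough to consider $v\in C_0^\infty(\R^2)$. In the limit we use the Fatou lemma for $Q_R$.

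We take $M=M_{\mu_0}$. Its properties follow from \eqref{numbers} and lemmas \ref{linear} and \ref{nonlinear}, since $1-3\cdot0.332=\frac1{250}$.

Next let $\mu_1(s)=2\sgn(s)e^{-\frac32|s|}$. It satisfies \eqref{kernel}, and
$$W_{\mu_1}(q)=\frac{15}2-\frac{45}{\frac{25}4+q}\geq\frac3{10}.$$
By lemma \ref{linear} and \eqref{wirt} we deduce
$$(-\Delta v,M_{\mu_1}v)\geq\frac17\int\Big(\frac{|\nabla_\tau v|^2}r+\frac{|v-v(0)|^2}{r^3}\Big)dy.$$
By lemmas \ref{nonlinear} and \ref{radial}, the operator $M_R=M_{\mu_1}+\epsilon L_R$ has the required properties if $\epsilon>0$ is a small absolute constant.

\hfill$\Box$

\section{Proof of theorems \ref{main} and \ref{schr}}

In this section the multipliers and the functionals $P$, $Q_R$ act on the variable $y$. Integration in $z$ is absent when $n=2$.

\begin{prop}\label{dyn}
Let $n\geq2$, $p>1$, and let $u\in X$ be a solution to \eqref{wave}. Let $(N,Q)$ be either $(M,0)$ or $(M_R,cQ_R)$, with the notation of proposition \ref{stat}. Then for every $T>0$ we have
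\begin{equation}\label{dynest}
\int_{-T}^T\int\Big(Q(u)+(F(u),Nu)_{L^2_y}\Big)\,dzdt\leq CE.
\end{equation}
If $u$ solves \eqref{nls} and has the regularity assumed in theorem \ref{schr}, then \eqref{dynest} holds with $\sup_t\|(-\Delta_y)^{\frac14}u(t)\|_{L^2}^2$ in place of $E$.
\end{prop}

\noindent{\bf Proof.}
We denote by a subscript $\epsilon$ the convolution in $x$ with a standard mollifier. By \eqref{X}, for every $k$ the functions $\nabla_{t,x}u_\epsilon$ and $mu_\epsilon$ belong to $\mathcal C(\R;H^k)$, and $\partial_t^2u_\epsilon\in L^1_{loc}(\R;H^k)$. The operator $N=\tilde N\nabla_y$ commutes with $\partial_t$ and $\nabla_z$. By skew--symmetry we therefore have, in $L^2(\R^n)$,
$$(\partial_tu_\epsilon,N\partial_tu_\epsilon)=0,\qquad m^2(u_\epsilon,Nu_\epsilon)=0,$$
$$(\Delta_zu_\epsilon,Nu_\epsilon)=-(\nabla_zu_\epsilon,N\nabla_zu_\epsilon)=0.$$
Hence the equation gives
\begin{equation}\label{ident}
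-\frac d{dt}(\partial_tu_\epsilon,Nu_\epsilon)=(-\Delta_yu_\epsilon,Nu_\epsilon)+(F(u)_\epsilon,Nu_\epsilon).
\end{equation}
We integrate over $(-T,T)$ and apply \eqref{statlin} for a.e. $(t,z)$. The boundary terms are controlled by
$$|(\partial_tu_\epsilon,Nu_\epsilon)|\leq\|N\|\,\|\partial_tu\|_{L^2}\|\nabla_yu\|_{L^2}\leq\|N\|\,E.$$
As $\epsilon\to0$ we have $F(u)_\epsilon\to F(u)$ in $L^1((-T,T);L^2)$, while $\nabla_yu_\epsilon\to\nabla_yu$ and $Nu_\epsilon\to Nu$ in $\mathcal C([-T,T];L^2)$. The Fatou lemma now gives \eqref{dynest}.

For \eqref{nls} the same cancellations show that the r.h.s. of \eqref{ident} is the derivative of $\frac12(iu_\epsilon,Nu_\epsilon)$. By \eqref{mult}, the form $\int Nv\,\bar w\,dy$ is bounded both by $\|N\|\|\nabla v\|_{L^2}\|w\|_{L^2}$ and by $\|N\|\|v\|_{L^2}\|\nabla w\|_{L^2}$. The three lines lemma, applied to the powers of $-\Delta_y$, yields
$$|(iu_\epsilon,Nu_\epsilon)|\leq\|N\|\,\|(-\Delta_y)^{\frac14}u\|_{L^2}^2.$$
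We conclude as before.

\hfill$\Box$

\noindent{\bf Proof of theorems \ref{main} and \ref{schr}.}
We write the argument for \eqref{wave}; the one for \eqref{nls} is identical. For a.e. $(t,z)$ we have $u(t,\cdot,z)\in Y$. We combine \eqref{dynest} for $N=M$ with \eqref{statM} and let $T\to\infty$. This gives
\begin{equation}\label{pot}
\int_\R\int_{\R^n}\frac{|u|^{p+1}}{|y|}\,dxdt\leq CE.
\end{equation}
Next we use \eqref{dynest} for $N=M_R$. By \eqref{statMR} and \eqref{pot} we get
\begin{equation}\label{grad}
\int_\R\int Q_R(u)\,dzdt\leq CE\qquad\forall R>0.
\end{equation}
Finally notice that on $\R^2$
$$\frac1R\int_{r<R}|\nabla v|^2\,dy\leq\sum_{k\geq1}2^{-k}Q_{2^{-k}R}(v).$$
Together with \eqref{pot} and \eqref{grad} this proves \eqref{mainest}.

\hfill$\Box$

\begin{remark}\label{anyp}
The passage from \eqref{pot} to \eqref{mainest} is valid for every $p>1$.
\end{remark}

\section{Proof of theorem \ref{low}}

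In this section $n\in\{1,2\}$, $m=0$, $r=|x|$ and $E>0$. We put
$$\gamma=\frac4{p-1}+2-n>0,\qquad\delta=\frac\kappa2,\qquad\epsilon=\frac\delta4.$$

Let $V(t,x)$ be a vector field and $\phi(t,x)$ a real function. Multiplying \eqref{wave} by $V\cdot\nabla u+\phi u$ we obtain
\begin{equation}\label{virial}
\begin{split}
-\frac d{dt}(\partial_tu,V\cdot\nabla u+\phi u)={}&\int\Big[\sum_{j,k}\partial_jV_k\re(\partial_ju\,\partial_k\bar u)
+\big(\tfrac12\dv V-\phi\big)\big(|\partial_tu|^2-|\nabla u|^2\big)\\
&\quad+\Big(\phi-\frac{\dv V}{p+1}\Big)|u|^{p+1}-\tfrac12\Delta\phi\,|u|^2\Big]dx\\
&-(\partial_tu,\partial_tV\cdot\nabla u+\partial_t\phi\,u).
\end{split}
\end{equation}
The coefficients used below are smooth in $x$ and Lipschitz in $t$, with $V$ bounded and $\phi=O((1+r)^{-1})$. Since $F(u)\in\mathcal C(\R;L^2)$, the identity is justified by mollification, as in proposition \ref{dyn}.

\begin{lem}\label{moving}
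Let $R:\R\to(0,\infty)$ be $\epsilon$--Lipschitz, with $R(t)\to\infty$ as $|t|\to\infty$. Then
\begin{equation}\label{star}
\int_\R\frac1{R}\int_{r<R}e\,dxdt+(n-1)\int_\R\int\frac{|u|^{p+1}}{R+r}\,dxdt\leq C_1\Big(E+\int_\R R^{-1-\gamma}dt\Big),
\end{equation}
where $R=R(t)$ and $C_1$ depends only on $p$.
\end{lem}

\noindent{\bf Proof.}
Fix a smooth nonincreasing function $\chi$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Fix also an integer $k\geq2+\frac4{p-1}$, and let $a(\rho)=\int_0^\rho\chi^k$. From now on $\chi$ and $a$ are evaluated at $r/R(t)$. In \eqref{virial} we choose
$$V=a\,\frac xr,\qquad\phi=\frac12\dv V-\delta\beta,\qquad\hbox{where }\beta=\frac{\chi^k}R.$$
Then $\dv V=\beta+(n-1)\frac ar$, and $\frac ar$ is comparable to $\frac1{R+r}$. Since $a$ is concave, the symmetric matrix $(\partial_jV_k)$ is at least $\beta\,\mathrm{Id}$. Hence the first three terms under the integral in \eqref{virial} are bounded from below by
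\begin{equation}\label{good}
\delta\beta\,|\nabla_{t,x}u|^2+\delta\Big(\beta+(n-1)\frac ar\Big)|u|^{p+1}.
\end{equation}
A direct computation gives
$$|\partial_tV|\leq2\epsilon\beta,\qquad|\partial_t\phi|\leq C\frac{\chi^{k-1}}{R^2},\qquad
|\Delta\phi|\leq C\frac{\chi^{k-2}}{R^3}+\frac{C(n-1)}{(R+r)^3}.$$
Thus the remaining terms in \eqref{virial} are pointwise bounded by
$$\frac\delta2\beta\,|\nabla_{t,x}u|^2+C\Big(\frac{\chi^{k-2}}{R^3}+\frac{n-1}{(R+r)^3}\Big)|u|^2.$$
By the choice of $k$ we have $\chi^{k-2}\leq\chi^{\frac{2k}{p+1}}$. The Young inequality then gives, for every $\eta>0$,
$$\Big(\frac{\chi^{k-2}}{R^3}+\frac{n-1}{(R+r)^3}\Big)|u|^2\leq\eta\Big(\beta+\frac{n-1}{R+r}\Big)|u|^{p+1}+C_\eta(R+r)^{-3-\frac4{p-1}}.$$
The integral in $x$ of the last term is a constant times $R^{-1-\gamma}$. For small $\eta$ the other terms are absorbed by \eqref{good}.

In the same way $\int\phi^2|u|^2dx\leq C(E+R^{-\gamma})$, and so
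$$|(\partial_tu,V\cdot\nabla u+\phi u)|\leq C(E+R^{-\gamma}).$$
We get \eqref{star} by integrating \eqref{virial} over $(-T,T)$ and letting $T\to\infty$.

\hfill$\Box$

\noindent{\bf Proof of theorem \ref{low}.}

\vspace{0.1cm}

{\em First step: choice of the scale}

\vspace{0.1cm}

\noindent Let $\mathcal E(t,\rho)=\int_{r<\rho}e(t,x)\,dx$, and let $\Lambda>0$ be a constant to be fixed. We define $\lambda(t)>0$ as the unique solution of
$$\lambda^\gamma\,\mathcal E(t,\lambda)=\Lambda.$$
By finite speed of propagation $\mathcal E(t,\rho)\leq\mathcal E(t',\rho+|t-t'|)$. Hence $\lambda$ is $1$--Lipschitz. Fix $T>0$ and put
$$R(t)=\min_{|s|\leq T}\big(4\lambda(s)+\epsilon|t-s|\big),\qquad G=\{t\in\R:\ R(t)\geq\lambda(t)\}.$$
The function $R$ is positive and $\epsilon$--Lipschitz, and it grows linearly at infinity. In particular $\int R^{-1-\gamma}dt<\infty$. Moreover $R\leq4\lambda$ on $[-T,T]$.

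We claim that there is a constant $C_2$, depending only on $p$, such that
\begin{equation}\label{cover}
\int_\R R^{-1-\gamma}dt\leq C_2\int_GR^{-1-\gamma}dt.
\end{equation}
Given $t$, let $s$ achieve the minimum that defines $R(t)$. The Lipschitz bound shows that $R(s)=4\lambda(s)$. If $|t'-s|\leq\lambda(s)$, then
$$\lambda(t')\leq2\lambda(s),\qquad3\lambda(s)\leq R(t')\leq5\lambda(s),\qquad R(t')+\epsilon|t-t'|\leq2R(t).$$
All such $t'$ belong to $G$, and therefore
$$\frac25\,(2R(t))^{-1-\gamma}\leq\int_G\frac{dt'}{R(t')\,\big(R(t')+\epsilon|t-t'|\big)^{1+\gamma}}.$$
The integral in $t$ of the r.h.s. equals $\frac2{\epsilon\gamma}\int_GR^{-1-\gamma}dt'$. This proves \eqref{cover}.

\vspace{0.1cm}

{\em Second step: absorption of the error}

\vspace{0.1cm}

\noindent For $t\in G$ we have $\mathcal E(t,R(t))\geq\Lambda R(t)^{-\gamma}$. By \eqref{star} and \eqref{cover} we deduce
$$\Lambda\int_GR^{-1-\gamma}dt\leq C_1E+C_1C_2\int_GR^{-1-\gamma}dt.$$
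We fix $\Lambda=2C_1C_2$. Using again \eqref{cover} and \eqref{star} we get
\begin{equation}\label{outer}
\int_\R R^{-1-\gamma}dt+(n-1)\int_\R\int\frac{|u|^{p+1}}{R+r}\,dxdt\leq CE.
\end{equation}

\vspace{0.1cm}

{\em Third step: the region $r<R/4$}

\vspace{0.1cm}

\noindent Let $|t|\leq T$ and $\rho=R(t)/4$. Since $\rho\leq\lambda(t)$, we have $\rho^\gamma\mathcal E(t,\rho)\leq\Lambda$. Hence the function $v(x)=\rho^{\frac2{p-1}}u(t,\rho x)$ satisfies
$$\int_{r<1}(|\nabla v|^2+|v|^{p+1})\,dx\leq C.$$
By the Sobolev embedding on the unit ball, $\int_{r<1}r^{-1}|v|^{p+1}dx\leq C$ if $n=2$, and $|v(0)|\leq C$ if $n=1$. Undoing the scaling we find, respectively,
$$\int_{r<R/4}\frac{|u|^{p+1}}r\,dx\leq CR^{-1-\gamma},\qquad|u(t,0)|^{p+1}\leq CR^{-1-\gamma}.$$
We integrate these bounds over $(-T,T)$ and use \eqref{outer}. The constants do not depend on $T$, so we may let $T\to\infty$.

If $n=2$ we also use that $\frac1r\leq\frac5{R+r}$ for $r\geq R/4$. We obtain \eqref{pot}, and \eqref{mainest} follows by remark \ref{anyp}.

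If $n=1$ we obtain, by translation invariance,
\begin{equation}\label{point}
\sup_{x\in\R}\int_\R|u(t,x)|^{p+1}dt\leq CE.
\end{equation}
Now we use \eqref{virial} with $\phi=0$ and $V=V(x)$, where $0\leq V\leq1$ and $0\leq V'\in C_0^\infty(\R)$. This gives
$$\int_{-T}^T\int V'\Big(e-\frac2{p+1}|u|^{p+1}\Big)dxdt\leq2E.$$
By \eqref{point} we deduce $\int\int V'e\,dxdt\leq CE$. Since $V'$ can be any smooth compactly supported probability density, \eqref{line} follows.

\hfill$\Box$

\section{Proof of corollary \ref{axial}}

We may assume that $u$ depends only on $(t,r,z)$, with $r=|y|$. We divide the half--plane $\{(r,z):r>0\}$ into the squares
$$S=[l,2l]\times[jl,(j+1)l],\qquad l\in2^{\mathbf Z},\quad j\in\mathbf Z.$$
At each time the two--dimensional Gagliardo--Nirenberg inequality gives
$$\int_S|u|^8\,drdz\leq C\int_S|u|^6\,drdz\int_S\big(|\nabla u|^2+l^{-2}|u|^2\big)\,drdz.$$
Let $\tilde S\subset\R^3$ be the solid obtained by rotating $S$. Its volume is comparable to $l^3$, and $r$ is comparable to $l$ on it. By the H\"older and Sobolev inequalities we get
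$$\int_{\tilde S}|u|^8dx\leq C\big(\|\nabla u\|_{L^2(\R^3)}^2+\|u\|_{L^6(\R^3)}^2\big)\int_{\tilde S}\frac{|u|^6}{|y|}\,dx
\leq CE\int_{\tilde S}\frac{|u|^6}{|y|}\,dx.$$
We sum over the squares, integrate in time and apply theorem \ref{main}.

\hfill$\Box$

\section{Appendix I}

Here we prove the inequality used in lemma \ref{nonlinear}. Recall that $\omega$, $s_0$ and $B$ are defined in \eqref{B}.

\begin{prop}\label{twopoint}
Let $1<p\leq5$ and $s\geq0$. Let $v_1,v_2$ be complex functions on a measure space such that $\int|v_1|^{p+1}d\nu=P$ and $\int|v_2|^{p+1}d\nu=e^{-s}P$. Then
$$\int\big|\re\big(F(v_1)\bar v_2-F(v_2)\bar v_1\big)\big|\,d\nu\leq6\kappa\,e^{-s/2}B(s)\,P.$$
\end{prop}

\noindent{\bf Proof.}
Put $\alpha=|v_1|^{\frac{p+1}6}$ and $\beta=|v_2|^{\frac{p+1}6}$. The integrand vanishes where $\alpha\beta=0$. Elsewhere let $\sigma=6|\log(\alpha/\beta)|$. Since $\kappa\leq\frac13$ and $\sinh$ is convex on $[0,\infty)$, the integrand is at most
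\begin{equation}\label{reduce}
\begin{split}
|v_1||v_2|\,\big||v_1|^{p-1}-|v_2|^{p-1}\big|&=2\alpha^3\beta^3\sinh(\kappa\sigma)\\
&\leq6\kappa\,\alpha^3\beta^3\sinh\frac\sigma3=3\kappa\,\alpha\beta\,|\alpha^4-\beta^4|.
\end{split}
\end{equation}
Next we use the identity
$$\alpha^6+\beta^6-2\alpha\beta(\alpha^4-\beta^4)=(\alpha^2+\beta^2)(\alpha^2-\alpha\beta-\beta^2)^2,$$
together with the one obtained by exchanging $\alpha$ and $\beta$. They show that $|t^{1/6}-t^{5/6}|\leq\frac{1+t}2$ for all $t\geq0$, with tangency at $t_0=\omega^{-6}=e^{-s_0}$. Moreover $t^{1/6}-t^{5/6}$ is concave on $[0,1]$. Therefore the function
$$\Gamma(t)=\begin{cases}t^{1/6}-t^{5/6}&\hbox{if }0\leq t\leq t_0,\\ \frac{1+t}2&\hbox{if }t\geq t_0,\end{cases}$$
is concave, increasing and of class $C^1$ on $(0,\infty)$, and it dominates $|t^{1/6}-t^{5/6}|$. Bounding $\Gamma$ by its tangent at $t_1=e^{-s}$, we get
$$\alpha\beta\,|\alpha^4-\beta^4|\leq\Gamma(t_1)\,\alpha^6+\Gamma'(t_1)\,(\beta^6-t_1\alpha^6).$$
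The last term has integral zero, and $\Gamma(e^{-s})=2e^{-s/2}B(s)$. In view of \eqref{reduce} the proof is complete.

\hfill$\Box$

\section{Appendix II}

In this appendix we check that the kernel \eqref{mu0} satisfies \eqref{kernel} and \eqref{numbers}. Its coefficients are
$$c_1=1.335,\qquad c_{3/2}=-1.96,\qquad c_2=0.75.$$

\vspace{0.1cm}

{\em Proof of \eqref{kernel}}

\vspace{0.1cm}

\noindent We have $\frac43c_1+\frac12c_{3/2}+\frac4{15}c_2=1.78-0.98+0.2=1$.

\vspace{0.1cm}

{\em Positivity of $W_{\mu_0}$}

\vspace{0.1cm}

\noindent Since $c_1+c_{3/2}+c_2=\frac18$, the constant terms in \eqref{W} cancel. What remains is
\begin{equation*}
\begin{split}
W_{\mu_0}(q)&=\frac3{80}\Big(\frac5{q+1}-\frac{445}{q+4}+\frac{1176}{q+\frac{25}4}-\frac{735}{q+9}\Big)\\
&=\frac3{80}\cdot\frac{4q^3+4241q^2+1936q+219}{(q+1)(q+4)(4q+25)(q+9)},
\end{split}
\end{equation*}
which is positive for $q\geq0$.

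\vspace{0.1cm}

{\em Estimate of the integral in \eqref{numbers}}

\vspace{0.1cm}

\noindent For $s>0$ the function $e^s\mu_0(s)$ is a quadratic polynomial in $e^{-s/2}$ with discriminant $1.96^2-3\cdot1.335<0$. Hence $\mu_0>0$ on $(0,\infty)$, and
$$\int_0^\infty B|\mu_0|\,ds=\sum_bc_bI(b),\qquad I(b)=\int_0^\infty B(s)e^{-bs}ds.$$
The function $B$ is of class $C^1$, with
$$B(0)=\tfrac12,\qquad B'(0)=0,\qquad B(s_0)=\tfrac{\sqrt5}2,\qquad B'(s_0)=\tfrac12.$$
Moreover $B''=\frac14B$ on $(0,s_0)$ and $B''=\frac19B$ on $(s_0,\infty)$. Integrating by parts twice on each of these intervals we obtain
$$I(b)=\frac{2b}{4b^2-1}-\frac{5\,(1+\sqrt5\,b)\,\omega^{-6b}}{2\,(4b^2-1)(9b^2-1)}.$$
Since $\omega^{-6}=9-4\sqrt5$ and $\omega^{-9}=17\sqrt5-38$, this gives
$$I(1)=0.64788\ldots<0.6479,\qquad I(\tfrac32)=0.37407\ldots>0.374,\qquad I(2)<\tfrac4{15}.$$
Therefore
$$\int_0^\infty B|\mu_0|\,ds<1.335\cdot0.6479-1.96\cdot0.374+0.2=0.3319065<0.332.$$

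\hfill$\Box$

\end{document}
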